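\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rg}{\mathscr R}
\newcommand{\Ks}{\mathscr K}
\newcommand{\Lat}{\mathscr L}
\newcommand{\Us}{\mathscr U}
\newcommand{\E}{\mathscr E}
\newcommand{\mA}{\mathsf A}
\newcommand{\mF}{\mathsf F}
\newcommand{\mL}{\mathsf L}
\newcommand{\pp}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stability, regularity and coarse-graining]{The role of stability in the regularity and coarse-graining of atomistic equilibria}
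\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atomistic-to-continuum coupling methods presuppose that an atomistic equilibrium is smooth away from its defects. We show that this follows from stability, for analytic multi-body potentials on simple lattices and multi-lattices. The number, nature and arrangement of the defects are arbitrary, and the strain may be large. In two dimensions the strain satisfies analytic bounds on the scale of the distance to the nearest defect. In three dimensions such bounds hold outside a small exceptional set.

Two consequences hold in both dimensions: (i) uniformly stable, defect-free equilibria converge, along subsequences, to solutions of the Cauchy--Born equations; (ii) every stable periodic equilibrium of $N^d$ cells with $n$ defect sites is reproduced to accuracy $\tau$ by a patch test consistent method with $O((n+1)\log^{2d}(N/\tau))$ unknowns and site energies.
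\end{abstract}

\maketitle

\section{Introduction}

The elastic field of a crystal defect extends over many atomic spacings, but it is expected to vary slowly except near the defect itself. Atomistic-to-continuum coupling methods (a/c methods), beginning with the quasicontinuum method \cite{TOP}, are built on this expectation. They retain every atom near the defects and describe the rest of the crystal with few degrees of freedom; see \cite{Acta} for a review.

The same expectation underlies their error analysis. Ortner \cite{Or} proved in 2D that the modelling error of a coupling that passes the patch test is controlled by second differences of the exact solution. Such a bound is useful only if these differences are small. It is pointed out in \cite[\S2.3.1]{Or} that no regularity theory was available to guarantee this, and multi-lattices are singled out as a harder case.

Regularity has since been established in two situations. For a single defect in an infinite crystal, with finite energy relative to a prescribed far field, sharp decay rates and expansions are known \cite{EOS,OO,CNO,BHO}. They are the basis of the available convergence theorems for defects, such as \cite{LOSV}. Secondly, regular equilibria have been \emph{constructed}, near a given smooth Cauchy--Born solution \cite{EM,OT,BS} or near a superposition of well separated defects \cite{HO}. For certain spring models it is also known that global minimisers under affine boundary conditions near a rotation are affine \cite{FT,CDKM}.

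These results do not apply to a typical state of a simulation, which has many defects and large strains, and of which one knows only that it is a stable equilibrium. The continuum theory suggests that nothing can be said about such a state. Lipschitz solutions of elliptic Euler--Lagrange systems can be nowhere $C^1$ \cite{MS}, even if their second variation is uniformly positive \cite{KT}.

We will see that lattices are better behaved. Call a site a defect if the strain changes there, over \emph{one} atomic spacing, by more than a fixed threshold. Theorem~\ref{th:main}, our main result, shows that stability turns this bound at the smallest scale into regularity on all scales. To our knowledge it is the first regularity theorem for atomistic equilibria with arbitrary defects and large strain.

Several ingredients are adapted from the theory of elliptic equations. Testing the second variation with a derivative of the solution is the standard device for stable solutions (see, e.g., \cite{CFRS}), and a smallness condition on local oscillations of the gradient appears in \cite{KT}. We also use a blow-up argument \cite{Gi}, point selection as in \cite{Sch}, and the majorant method for analyticity \cite{Mo}.

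\subsection{Outline}
\S\ref{sec:model} introduces the model and defines defects and stability. \S\ref{sec:aux} provides a discrete chain rule and a Caccioppoli inequality. \S\ref{sec:reg} contains the main result and a discussion of its hypotheses. In \S\ref{sec:ac} we apply it to the modelling error estimate of \cite{Or}, to the Cauchy--Born rule, and to the complexity of coarse-graining. One technical proof is deferred to Appendix~\ref{sec:app}.

\subsection{Sketch of the main result}
We use lattice units. Let $y$ be an equilibrium of a crystal with period $N$, and let $g$ be its strain. Suppose that the Hessian of the energy is coercive with constant $\gamma>0$, which is the usual hypothesis in the analysis of a/c methods. Let $S$ be the set of defect sites and $n$ their number per period. We prove the following, with constants independent of $y$, $N$ and $S$.
\begin{itemize}
\item[(i)] \emph{Global bound.} $\sum_{x\notin S}|\pp g(x)|^2\le Cn$. In particular, a stable periodic equilibrium without defects is homogeneous.
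\item[(ii)] \emph{Local bounds.} In 2D, for $j$ up to a multiple of $\dist(x,S)^{1/2}$,
\[
|\pp^j g(x)|\le j!\,C^j\dist(x,S)^{-j}.
\]
In 3D, analogous bounds hold outside a set whose size is at most that of a curve.
\item[(iii)] \emph{Cauchy--Born rule.} Continuum limits of such equilibria solve the Cauchy--Born equations away from the defects. No continuum solution is assumed to exist.
\item[(iv)] \emph{Complexity.} In 2D and 3D, $y$ is approximated to accuracy $\tau$ by a method without ghost forces whose size is at most $C(n+1)\log^{2d}(N/\tau)$.
\end{itemize}
Statement (iv) makes precise the idea behind the quasicontinuum method: the size of the problem is governed by the number of defects, and only logarithmically by the number of atoms.

\subsection{Basic notational conventions}
Throughout, $d\in\{2,3\}$. On $\Z^d$ we use the maximum norm, and $Q_t(x):=\{x'\in\Z^d:|x'-x|\le t\}$. All other finite-dimensional spaces carry the Euclidean norm. For a lattice function $f$ and a tuple $I=(i_1,\dots,i_j)$ of length $|I|=j$ we write
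\[
\pp_if(x):=f(x+e_i)-f(x),\qquad \pp_I:=\pp_{i_1}\cdots\pp_{i_j},\qquad |\pp^jf(x)|:=\max_{|I|=j}|\pp_If(x)|.
\]
When the centre $x$ is understood, $\|f\|_{q,t}$ is the $q$-th root of the average of $|f|^q$ over $Q_t(x)$. Unless stated otherwise, constants depend only on the data $d,m,m',\Rg,V,\Ks,\gamma$ of \S\ref{sec:model}.

\section{Atomistic Equilibria and their Defects}\label{sec:model}

\subsection{The atomistic model}

\subsubsection{Deformations}
A deformation is a map $y=(Y,p):\Z^d\to\R^m\times\R^{m'}$. For a simple lattice $m'=0$. For a multi-lattice, $Y(x)$ is the position of one atom of the cell $x$, and the shift $p(x)$ lists the positions of the others relative to it. We fix a finite interaction range $\Rg\subset\Z^d\setminus\{0\}$ containing $e_1,\dots,e_d$, and put $r_0:=\max_{r\in\Rg}|r|$. The \emph{strain} of $y$ is the stencil
\[
g(x):=Dy(x):=\Big(\big(y(x+r)-y(x)\big)_{r\in\Rg},\ p(x)\Big).
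\]
The operator $D$ commutes with $\pp_i$ and annihilates constants in $\R^m\times\{0\}$, and $\pp_iy$ is a component of $g$. A homogeneous deformation $y(x)=(\mF x,p)$ has the constant strain
\[
\mL(\mF,p):=\big((\mF r,0)_{r\in\Rg},\,p\big),\qquad |\mL(\mF,p)|^2\ge|\mF|^2+|p|^2 .
\]

\subsubsection{The energy}
Let $N\ge2$ and $\Lat:=\{0,\dots,N-1\}^d$. Let $\Us$ be the space of $N\Z^d$-periodic displacements, and $\|Dv\|^2:=\sum_{x\in\Lat}|Dv(x)|^2$ for $v\in\Us$. For a macroscopic strain $\mF$ and $y\in(\mF x,0)+\Us$ we set
\[
\E(y):=\sum_{x\in\Lat}V_x\big(Dy(x)\big).
\]
The site potentials $V_x$ are periodic in $x$ and of class $C^2$ near $g(x)$. They may differ from a bulk potential $V$ at any number of sites, for example to model impurities. We write
\[
\sigma(x):=V_x'(g(x)),\qquad \mA(x):=V_x''(g(x)).
\]

\subsubsection{Assumptions on the bulk potential}
We fix an arbitrary compact set $\Ks$ of stencils and assume that $V$ is real analytic near $\Ks$. Then there are $\kappa\in(0,1]$ and $B\ge1$ such that, at all stencils within distance $\kappa$ of $\Ks$,
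\begin{equation}\label{eq:V}
\|V''\|\le B,\qquad \|V^{(k+1)}\|+\|V^{(k+2)}\|\le B^kk!\quad(k\ge1).
\end{equation}
No convexity or symmetry is required, and $\Ks$ need not be small or connected.

\subsection{Defects and stability}
Fix $\gamma>0$ and define the threshold $\delta_*:=\min\{\kappa,\gamma/B\}$.

\begin{definition}[Defect Sites]
A site $x$ is a \emph{defect site} of $y$ unless
\[
V_x=V,\qquad g(x)\in\Ks,\qquad\text{and}\qquad|\pp g(x)|\le\delta_*.
\]
The set of defect sites is $S$, and in the periodic setting $n:=\#(S\cap\Lat)$.
\end{definition}

\begin{definition}[Stable Equilibria]
Consider the conditions
\begin{equation}\label{eq:stab}
\sum_x\ip{\sigma}{Dv}=0,\qquad \sum_x\ip{\mA Dv}{Dv}\ge\gamma\sum_x|Dv|^2 .
\end{equation}
A deformation $y\in(\mF x,0)+\Us$ is a \emph{stable periodic equilibrium} if they hold for all $v\in\Us$, with sums over $\Lat$. An arbitrary deformation is a \emph{defect-free stable equilibrium in} $U\subset\Z^d$ if $U\cap S=\emptyset$ and they hold, with sums over $U$, for all finitely supported $v$ such that $Dv=0$ outside $U$.
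\end{definition}

By periodising test functions, a stable periodic equilibrium is a defect-free stable equilibrium in every cube $Q_\rho(x)$ that misses $S$ and satisfies $2\rho+1\le N$.

\subsection{Remarks on the atomistic model}
The condition on $\pp g$ is of the same kind as the centrosymmetry criterion used to locate defects in simulations \cite{KPH}. It restricts the strain very little: it allows changes of order one over distances $1/\delta_*$, and oscillations of size $\delta_*$ from one site to the next.

The local notion makes no reference to anything outside $U$. It therefore applies in any region of a body whose atoms can be labelled by a lattice, whether the surroundings contain surfaces, cracks, grain boundaries or dislocations. In the periodic setting one labelling is used throughout, so that slipped surfaces are counted in $n$.

\section{Auxiliary Results}\label{sec:aux}

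\subsection{Discrete Sobolev inequalities}\label{sec:sob}
Let $t\ge1$. The Poincar\'e inequality and the embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$, applied to multilinear interpolants, give
\begin{equation}\label{eq:sob}
\begin{gathered}
\inf_c\|f-c\|_{2,t}\le Ct\|\pp f\|_{2,t},\qquad \|f\|_{6,t}\le C\big(\|f\|_{2,t}+t\|\pp f\|_{2,t}\big),\\
|f(x)|\le C\big(\|f\|_{2,t}+t\|\pp f\|_{2,t}+t^2\|\pp^2f\|_{2,t}\big).
\end{gathered}
\end{equation}
Given $\eps_k\to0$, we regard a lattice function $f_k$ as a function of $\xi\in\Omega\subset\R^d$ through $x=\lfloor\xi/\eps_k\rfloor$. Suppose that $f_k$ and $\eps_k^{-1}\pp_if_k$ are bounded in $L^2_{\rm loc}(\Omega)$. By Rellich's theorem, a subsequence of $f_k$ converges in $L^2_{\rm loc}$ to some $f\in H^1_{\rm loc}$, and $\eps_k^{-1}(f_k(\cdot+r)-f_k)\rightharpoonup\nabla f\,r$ for each $r\in\Z^d$. For $\varphi,\psi\in C_c^\infty(\Omega)$ we will use the test functions
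\begin{equation}\label{eq:test}
v_k(x):=\big(\eps_k^{-1}\varphi(\eps_kx),\,\psi(\eps_kx)\big),\qquad\text{for which}\quad Dv_k\to\mL(\nabla\varphi,\psi)\text{ uniformly.}
\end{equation}

\subsection{A discrete chain rule}
Let $I=(i_1,\dots,i_l)$. For $J\subset\{1,\dots,l\}$ and $s\in[0,1]^l$ define
\[
g_J(x;s):=\prod_{\nu\in J}\pp_{i_\nu}\prod_{\nu\notin J}(1+s_\nu\pp_{i_\nu})\,g(x).
\]
This is a convex combination, with weights independent of $x$, of translates of a difference of $g$ of order $\#J$. The translations consist of at most $l$ unit steps.

\begin{lemma}\label{th:chain}
If $\Phi$ is smooth near the values of $g_\emptyset(x;\cdot)$, then
\[
\pp_I[\Phi(g)](x)=\int_{[0,1]^l}\sum_\pi\Phi^{(\#\pi)}(g_\emptyset)\big[(g_J)_{J\in\pi}\big]\,{\rm d}s,
\]
where $\pi$ ranges over the partitions of $\{1,\dots,l\}$.
\end{lemma}
\begin{proof}
At a vertex $s$ of the cube, $g_\emptyset(x;s)=g(x+\sum_\nu s_\nu e_{i_\nu})$. Hence the left-hand side is the integral of $\pp_{s_1}\cdots\pp_{s_l}\Phi(g_\emptyset)$. The mixed derivative of $g_\emptyset$ in the variables $s_\nu$, $\nu\in J$, is $g_J$, and Fa\`a di Bruno's formula gives the result.
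\end{proof}

To sum over partitions we use that, for any numbers $\beta_i$,
\begin{equation}\label{eq:count}
\sum_{\#\pi=k}k!\prod_{J\in\pi}\beta_{\#J}=l!\sum_{\substack{l_1+\dots+l_k=l\\ l_\nu\ge1}}\ \prod_{\nu=1}^k\frac{\beta_{l_\nu}}{l_\nu!}.
\end{equation}

\subsection{A Caccioppoli inequality}
The next lemma holds on $\Z^d$ and on $\Z^d/N\Z^d$. For a finitely supported cut-off $\eta$ with values in $[0,1]$, let $U_\eta$ be the set of $x$ such that $\eta(x+r)\neq0$ for some $r\in\Rg\cup\{0\}$. Define
\[
\eta^\sharp(x):=\Big(\sum_{r\in\Rg}|\eta(x+r)-\eta(x)|^2\Big)^{1/2},\qquad \bar z(x):=\max_{r\in\Rg\cup\{0\}}|z(x+r)|.
\]

\begin{lemma}\label{th:cacc}
Let $z$ be a displacement and $\varsigma$ a stencil-valued function such that, on $U_\eta$,
\[
\|\mA\|\le B,\qquad|\varsigma-\mA Dz|\le\tfrac\gamma2|Dz|+F
\]
for some function $F\ge0$. Suppose that $\sum\ip{\varsigma}{D(\eta^2z)}=0$ and that the inequality in \eqref{eq:stab} holds for $v=\eta z$. Then
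\[
\sum\eta^2|Dz|^2\le C\sum_{U_\eta}\big((\eta^\sharp\bar z)^2+F^2\big).
\]
\end{lemma}
\begin{proof}
Put $\alpha:=\eta|Dz|$ and $\omega:=\eta^\sharp\bar z$. The product rule for differences gives
\[
|D(\eta z)-\eta Dz|\le\omega,\qquad|D(\eta^2z)-\eta^2Dz|\le(2\eta+\eta^\sharp)\omega .
\]
Since $|Dz|\le C\bar z$, we also have $\eta^\sharp|Dz|\le C\omega$. Therefore, on $U_\eta$,
\begin{align*}
\ip{\mA D(\eta z)}{D(\eta z)}&\le\ip{\mA Dz}{D(\eta^2z)}+C(\alpha\omega+\omega^2)\\
&\le\ip{\varsigma}{D(\eta^2z)}+\tfrac\gamma2\alpha^2+C(\alpha+\omega)(\omega+F).
\end{align*}
We sum over $U_\eta$. The first term on the right sums to zero, and the sum of the left-hand side is at least $\gamma\sum(\alpha^2-2\alpha\omega)$. Young's inequality completes the proof.
\end{proof}

\section{A General Regularity Result}\label{sec:reg}

We measure the variation of the strain in a cube by the scale-invariant quantity
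\[
\Theta(x,t):=t^{2-d}\sum_{Q_t(x)}|\pp g|^2 .
\]
Given a constant $a_0$, we say that $y$ is \emph{smooth at scale $t$ at the site $x$} if
\begin{equation}\label{eq:smooth}
|\pp^jg(x)|\le j!\,(a_0/t)^j\qquad\text{for all }j\ge1\text{ with }a_0j^2\le t .
\end{equation}
This condition becomes weaker if $a_0$ is increased or $t$ is decreased, and it is void for $t<a_0$.

\begin{theorem}[Regularity of Stable Equilibria]\label{th:main}
There exist $C$, $a_0\ge2$ and $\Theta_1>0$ with the following property. Let $\rho\ge2$, and let $y$ be a defect-free stable equilibrium in $Q_\rho(x_0)$. Then:
\begin{itemize}
\item[(i)] $\Theta(x_0,\rho/2)\le C$.
\item[(ii)] If $\Theta(x_0,\rho)\le\Theta_1$, then $y$ is smooth at scale $\rho$ throughout $Q_{\rho/8}(x_0)$.
\item[(iii)] If $d=2$, then $y$ is smooth at scale $\rho$ throughout $Q_{\rho/2}(x_0)$.
\item[(iv)] If $d=3$ and $1\le t\le\rho/4$, then $y$ is smooth at scale $t$ at all sites of $Q_{\rho/4}(x_0)$ outside a union of at most $C\rho/t$ cubes of radius $2t$.
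\end{itemize}
\end{theorem}

\begin{proof}[Outline of the proof]
A translate of an equilibrium is an equilibrium. Hence $\pp_iy$ solves the linearised equation up to an error that is quadratic in $\pp g$. The threshold $\delta_*$ makes this error smaller than the coercivity of the Hessian at $y$, and (i) follows (\S\ref{sec:second}). The argument never freezes the coefficients, which is why the strain may vary arbitrarily within $\Ks$.

For (ii), we show that a bound $|\pp g|\le1/t$ on a cube of radius $t$ controls all higher differences (\S\ref{sec:higher}), and that smallness of $\Theta$ passes to smaller cubes (\S\ref{sec:persist}). In \S\ref{sec:proof} these facts are combined, and (iii) and (iv) are deduced from (ii).
\end{proof}

\subsection{The estimate of second differences}\label{sec:second}

\begin{proposition}\label{th:second}
Let $y$ be a defect-free stable equilibrium in $U_\eta+\{0,1\}^d$. Alternatively, let $y$ be a stable periodic equilibrium, and let $\eta$ be a periodic cut-off for which this set misses $S$. Then, for all $c_i\in\R^m\times\{0\}$ and $z_i:=\pp_iy-c_i$,
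\begin{equation}\label{eq:second}
\sum\eta^2|\pp g|^2\le C\sum_{i=1}^d\sum(\eta^\sharp\bar z_i)^2,\qquad\text{and moreover}\qquad\sum\eta^2|\pp g|^2\le C\sum(\eta^\sharp)^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $v:=\eta^2z_i$. Testing the equilibrium equation with $v(\cdot-e_i)-v$ gives $\sum\ip{\pp_i\sigma}{Dv}=0$. We have $Dz_i=\pp_ig$. For $x\in U_\eta$, the segment from $g(x)$ to $g(x+e_i)$ lies within distance $\kappa$ of $\Ks$. Taylor's theorem and \eqref{eq:V} therefore give
\[
|\pp_i\sigma-\mA Dz_i|\le\tfrac B2|\pp_ig|^2\le\tfrac\gamma2|Dz_i| .
\]
Lemma~\ref{th:cacc}, with $F=0$, proves the first estimate. If $c_i=0$, then $\bar z_i\le|g|+|\pp_ig|\le C$ on $U_\eta$, which proves the second.
\end{proof}

Suppose that $t\ge4r_0$ and that $y$ is a defect-free stable equilibrium in $Q_{2t}(x)$. Choosing $\eta=1$ on $Q_t(x)$, $\eta=0$ outside $Q_{3t/2}(x)$ and $\eta^\sharp\le C/t$, we obtain
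\begin{equation}\label{eq:local}
\Theta(x,t)\le C\sum_{i=1}^d\|\pp_iy-c_i\|_{2,2t}^2 .
\end{equation}

\subsection{Higher differences}\label{sec:higher}
The following lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{th:higher}
There exist $a,\lambda\ge1$ with the following property. If $y$ is a defect-free stable equilibrium in $Q_\rho(x)$ and $|\pp g|\le1/\rho$ in this cube, then
\[
|\pp^jg(x)|\le\frac{j!}{a\,j^2}\Big(\frac a\rho\Big)^j\qquad\text{for all }j\ge1\text{ with }\lambda j^2\le\rho .
\]
\end{lemma}

\subsection{Passing to smaller cubes}\label{sec:persist}

\begin{lemma}\label{th:persist}
There exist $\theta\in(0,\frac18]$, $\Theta_0>0$ and $\rho_0\ge1$ with the following property. If $y$ is a defect-free stable equilibrium in $Q_\rho(x)$, $\rho\ge\rho_0$, and $\Theta(x,\rho)\le\Theta_0$, then $\Theta(x,\theta\rho)\le\Theta(x,\rho)$.
\end{lemma}
\begin{proof}
Fix $\theta$, to be specified in Step 3, and suppose that no $\Theta_0,\rho_0$ exist. Then there are equilibria $y_k$ as in the statement, with $x=0$ and $\rho_k\to\infty$, such that
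\[
0<\mu_k^2:=\Theta(0,\rho_k)\to0,\qquad\Theta(0,\theta\rho_k)>\mu_k^2 .
\]
We use \S\ref{sec:sob} with $\eps_k=1/\rho_k$ and $\Omega=(-1,1)^d$, and pass to subsequences freely.

\emph{Step 1. The limiting Hessian.} By the Poincar\'e inequality, $g_k$ converges in $L^2_{\rm loc}$ to a constant $G\in\Ks$, and $\pp_ig_k\to0$ in $L^2_{\rm loc}$. Let $\mA_*:=V''(G)$. Inserting \eqref{eq:test} into the stability inequality gives
\begin{equation}\label{eq:limstab}
\int\ip{\mA_*\mL(\nabla\varphi,\psi)}{\mL(\nabla\varphi,\psi)}\ge\gamma\int\big(|\nabla\varphi|^2+|\psi|^2\big).
\end{equation}
The choice $\varphi=0$ shows that $p\mapsto\ip{\mA_*\mL(\mF,p)}{\mL(\mF,p)}$ is uniformly convex. Its minimiser is a linear function $\mathsf T\mF$ of $\mF$, and we denote the minimum by $\mathbb C[\mF,\mF]$. The choice $\psi=\mathsf T\nabla\varphi$ in \eqref{eq:limstab} gives $\int\mathbb C[\nabla\varphi,\nabla\varphi]\ge\gamma\int|\nabla\varphi|^2$. Thus $\mathbb C$ satisfies the Legendre--Hadamard condition with constant $\gamma$, and $|\mathbb C|\le C$.

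\emph{Step 2. The limiting equation.} Fix $i$. Let $c_k:=(\text{mean of }\pp_iY_k\text{ over }Q_{\rho_k}(0),\,0)$ and
\[
z_k:=\mu_k^{-1}(\pp_iy_k-c_k).
\]
Then $\rho_kDz_k=\rho_k\mu_k^{-1}\pp_ig_k$ is bounded in $L^2$ by a constant $C$. This bounds $\rho_k$ times the differences of $z_k$, and also $\rho_k$ times its shift component. Hence $z_k\to(Z,0)$ strongly and $\rho_kDz_k\rightharpoonup\mL(\nabla Z,\chi)$ weakly in $L^2_{\rm loc}$, for some $Z$ and $\chi$ with $\|\nabla Z\|_{L^2}\le C$.

The differenced equilibrium equation reads
\[
\sum\ip{\bar\mA_kDz_k}{Dv_k}=0,\qquad\bar\mA_k:=\int_0^1V''(g_k+s\,\pp_ig_k)\,{\rm d}s .
\]
Since $\bar\mA_k\to\mA_*$ in $L^2_{\rm loc}$, we obtain $\int\ip{\mA_*\mL(\nabla Z,\chi)}{\mL(\nabla\varphi,\psi)}=0$ for all $\varphi,\psi$. This means that $\chi=\mathsf T\nabla Z$ and $\operatorname{div}(\mathbb C\nabla Z)=0$. The interior estimate for elliptic systems with constant coefficients \cite[Ch.~III]{Gi} gives $|\nabla Z|\le C$ on $[-\frac14,\frac14]^d$.

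\emph{Step 3. Conclusion.} Write $Z_i$ for the limit associated with the direction $i$. We apply \eqref{eq:local} with $t=\theta\rho_k$ and with the constants $c_k+\mu_k(Z_i(0),0)$. This gives
\[
1\le\limsup_k\mu_k^{-2}\Theta(0,\theta\rho_k)\le C\theta^{-d}\sum_i\int_{(-2\theta,2\theta)^d}|Z_i-Z_i(0)|^2\le C_*\theta^2 .
\]
The constant $C_*$ depends neither on $\theta$ nor on the sequence. Any $\theta$ with $C_*\theta^2<1$ yields a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsubsection{Part (i)}
If $\rho\ge8r_0$, use \eqref{eq:local} with $c_i=0$. Otherwise use $|\pp g|\le\delta_*$.

\subsubsection{Part (ii)}
We may assume that $\rho\ge2\rho_0$, since otherwise the claim is void for large $a_0$. Let $2\Theta_1\le\Theta_0$. For $x\in Q_{\rho/2}(x_0)$ we have $\Theta(x,\rho/2)\le2\Theta_1$. Iterating Lemma~\ref{th:persist} gives
\begin{equation}\label{eq:small}
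\Theta(x,t)\le C\Theta_1\qquad\text{for all }x\in Q_{\rho/2}(x_0)\text{ and }\rho_0\le t\le\rho/2 .
\end{equation}
The case $t=\rho_0$ shows that $|\pp g|^2\le C\Theta_1$ in $Q_{\rho/2}(x_0)$.

Let $x_1$ maximise $(\rho/2-|x-x_0|)\,|\pp g(x)|$ over this cube, and suppose that the maximum exceeds $1$. Put $t:=1/(2|\pp g(x_1)|)$. Then
\[
(C\Theta_1)^{-1/2}\le 2t<\rho/2-|x_1-x_0| .
\]
By maximality, $|\pp g|\le2|\pp g(x_1)|=1/t$ in $Q_t(x_1)$. If $\Theta_1$ is small, then $t\ge8\lambda$. Lemma~\ref{th:higher}, applied on cubes of radius $t/2$, then gives $|\pp^2g|\le8a^2t^{-2}$ in $Q_{t/2}(x_1)$.

With $c:=1/(32da^2)$, it follows that $|\pp g|\ge1/(4t)$ in $Q_{ct}(x_1)$. Hence $\Theta(x_1,ct)\ge c^2/16$. If $\Theta_1$ is so small that $ct\ge\rho_0$ and $C\Theta_1<c^2/16$, this contradicts \eqref{eq:small}.

The maximum is therefore at most $1$, so that $|\pp g|\le4/\rho$ in $Q_{\rho/4}(x_0)$. We conclude by applying Lemma~\ref{th:higher} on $Q_{\rho/8}(x)$ for each $x\in Q_{\rho/8}(x_0)$.

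\subsubsection{Part (iii)}
Let $x\in Q_{\rho/2}(x_0)$ and $t:=c\rho$, with a small constant $c\le\frac1{16}$. We may assume that $t\ge2r_0+2$. Let $\eta(x')$ equal $1$ for $|x'-x|\le t$, vanish for $|x'-x|\ge\rho/4$, and be affine in $\log|x'-x|$ in between. Since $d=2$,
\[
\sum(\eta^\sharp)^2\le\frac{C}{\log(1/c)} .
\]
By \eqref{eq:second}, $\Theta(x,t)\le\Theta_1$ if $c$ is small. Now apply (ii) on $Q_t(x)$, and enlarge $a_0$.

\subsubsection{Part (iv)}
By (ii), it is enough to cover the sites $x\in Q_{\rho/4}(x_0)$ with $\Theta(x,t)>\Theta_1$. Choose a maximal family of such sites whose cubes $Q_t(x)$ are disjoint. Each of these cubes contributes at least $\Theta_1t$ to the sum of $|\pp g|^2$ over $Q_{\rho/2}(x_0)$, which is at most $C\rho$ by (i). So there are at most $C\rho/t$ of them. By maximality, the concentric cubes of radius $2t$ cover all the sites in question. \qed

\subsection{Remarks on the conditions of Theorem \ref{th:main}}
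In the following examples $d=2$, $m=1$, $m'=0$ and $\Rg=\{e_1,e_2\}$.

\subsubsection{The threshold}
Let $V=(g_1^2-1)^2+\frac12g_2^2$. Every function of $x_1$ alone with increments $\pm1$ satisfies \eqref{eq:stab} with $\gamma=1$. Its strain can be arbitrarily rough, so the threshold cannot be omitted.

\subsubsection{The rate}
For $V=\frac12(g_1^2+g_2^2)$ and large $\rho$, the function $y=x_1x_2/\rho$ is a defect-free stable equilibrium in $Q_\rho(0)$ with $|\pp g|=1/\rho$. Thus the rate in (iii) is optimal. The faster decay in \cite{EOS} uses that the crystal is perfect outside a single core.

\subsubsection{Stability}
For $V=\frac12(g_1^2-g_2^2)$, every function of $x_1+x_2$ is an equilibrium. Hence stability cannot be omitted. However, each unstable or soft mode costs no more than one additional defect site. In particular, the theorem applies to saddle points.

\begin{proposition}
Let $y\in(\mF x,0)+\Us$ satisfy the equation in \eqref{eq:stab} for all $v\in\Us$. Let $k$ be the largest dimension of a subspace of $\Us$ on which the inequality in \eqref{eq:stab} fails for all $v\ne0$. Then there is a periodic set $S'$, with at most $k$ sites per period, such that $y$ is a defect-free stable equilibrium in $Q_\rho(x)$ for all integers $\rho\ge0$ with $2\rho<\min\{N,\dist(x,S\cup S')\}$.
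\end{proposition}
\begin{proof}
Consider the defect-free cubes of integer radius less than $N/2$ in which stability fails. Select one of least radius. Then select one of least radius among those that are disjoint from it modulo $N\Z^d$, and so on. The corresponding test functions have strains with disjoint supports, so the inequality fails on their span. Hence at most $k$ cubes are selected. Let $S'$ consist of their centres. Every unstable cube $Q_\rho(x)$ of this kind meets a selected cube of radius at most $\rho$, and therefore $\dist(x,S')\le2\rho$.
\end{proof}

\subsubsection{The exceptional set in 3D}
Minimisers of smooth, uniformly convex functionals in three dimensions can be singular \cite{MoS}. Partial regularity is therefore the natural counterpart of the continuum theory. We do not know whether the exceptional set in (iv) is needed on a lattice.

\section{Consequences for Atomistic/Continuum Model Coupling}\label{sec:ac}

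\subsection{A global bound}

\begin{theorem}\label{th:global}
Every stable periodic equilibrium satisfies
\begin{equation}\label{eq:global}
\sum_{x\in\Lat\setminus S}|\pp g(x)|^2\le Cn .
\end{equation}
If $n=0$, then $y$ is homogeneous. If $n\ge1$, then $y$ is smooth at scale $\frac12\dist(x,S)$ at every site $x$ if $d=2$, and at every site with $\dist(x,S)\ge Cn$ if $d=3$.
\end{theorem}
\begin{proof}
In \eqref{eq:second}, let $\eta=0$ within distance $r_0+1$ of $S$ and $\eta=1$ elsewhere. Then $\sum(\eta^\sharp)^2\le Cn$. The cut-off vanishes at no more than $Cn$ sites of $\Lat\setminus S$, and there $|\pp g|\le\delta_*$. This proves \eqref{eq:global}. If $n=0$, then $g$ is constant.

If $n\ge1$, then $\dist(x,S)\le N/2$, and we apply Theorem~\ref{th:main} with $\rho=\dist(x,S)-1$. For $d=2$ we use (iii). For $d=3$ we use (ii), since $\Theta(x,\rho)\le Cn/\rho$.
\end{proof}

\subsection{The modelling error of patch test consistent methods}
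Consider the setting of \cite{Or}, where $d=m=2$ and $m'=0$. The atomic spacing is $\eps=2/N$, and the deformation is $y^\eps(\eps x)=\eps y(x)$. Let $\E_{\rm a}$ be the energy of the perfect crystal, with $V''$ globally bounded. Let $\E_{\rm ac}$ be a coupling that satisfies the hypotheses of \cite[Thm.~6.1]{Or}: the patch test, energy consistency, the locality and scaling conditions, and a connected, fully resolved atomistic region with a resolved interface around it. That theorem states that
\begin{equation}\label{eq:or}
\mathcal E_q:=\|\delta\E_{\rm ac}(y^\eps)-\delta\E_{\rm a}(y^\eps)\|_{W^{-1,q}_\eps}\le M_{\rm ac}\,\eps\Big(\sum_T|T|\operatorname{osc}(\nabla y^\eps;\omega_T)^q\Big)^{1/q},
\end{equation}
with the usual interpretation for $q=\infty$. Here $T$ ranges over the atomistic triangles in the continuum and interface regions, and $\omega_T$ is an $O(\eps)$ neighbourhood of $T$. The symbol $\operatorname{osc}$ denotes the oscillation divided by $\eps$, and $M_{\rm ac}$ is the largest of the prefactors in that theorem. We can now bound the right-hand side a priori.

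\begin{corollary}
Let $y$ be a stable periodic equilibrium. Suppose that the continuum and interface regions have distance at least $2R\eps$ from $\eps S$, where $R\ge C$. Then
\[
\mathcal E_2\le CM_{\rm ac}\,\eps\sqrt{n/\log R},\qquad\mathcal E_\infty\le CM_{\rm ac}/R .
\]
\end{corollary}
\begin{proof}
The oscillation in \eqref{eq:or} is at most $C\eps^{-1}\max|\pp g(x)|$, the maximum being taken over $\dist(\eps x,T)\le C\eps$. These sites have distance at least $R$ from $S$. The second bound now follows from Theorem~\ref{th:global}.

For the first, let $\eta$ vanish for $\dist(x,S)\le\sqrt R$, equal $1$ for $\dist(x,S)\ge R$, and be affine in $\log\dist(x,S)$ in between. Each defect site contributes at most $C/\log R$ to $\sum(\eta^\sharp)^2$. By \eqref{eq:second}, $\sum\eta^2|\pp g|^2\le Cn/\log R$, and we insert this into \eqref{eq:or}.
\end{proof}

\subsection{The Cauchy--Born rule}
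The Cauchy--Born energy density is $W(\mF,p):=V(\mL(\mF,p))$. The results of \cite{EM,OT,BS} start from a smooth continuum solution and find an atomistic equilibrium near it. The next theorem goes in the opposite direction.

\begin{theorem}\label{th:cb}
Let $\Omega\subset\R^d$ be a domain and $\eps_k\to0$. Suppose that, for each compact $\Omega'\subset\Omega$ and all large $k$, $y_k$ is a defect-free stable equilibrium in $\Z^d\cap\eps_k^{-1}\Omega'$. Then, along a subsequence,
\[
Dy_k(\lfloor\cdot/\eps_k\rfloor)\to G=\mL(\nabla Y,p)\quad\text{in }L^q_{\rm loc}(\Omega)\text{ for all }q<\infty,
\]
where $G\in L^\infty\cap H^1_{\rm loc}$. The pair $(Y,p)$ is a weak solution of
\[
\operatorname{div}\pp_\mF W(\nabla Y,p)=0,\qquad\pp_pW(\nabla Y,p)=0,
\]
whose second variation is at least $\gamma\int(|\nabla\varphi|^2+|\psi|^2)$ for $\varphi,\psi\in C_c^\infty(\Omega)$.

There is a relatively closed set $\Sigma\subset\Omega$ with $\mathcal H^{d-2}(\Sigma)=0$, outside which $G$ is real analytic and the convergence is locally uniform. In particular, $\Sigma=\emptyset$ if $d=2$.
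\end{theorem}
\begin{proof}
By Theorem~\ref{th:main}(i) and \S\ref{sec:sob}, a subsequence of $g_k$ converges in $L^2_{\rm loc}$ to some $G\in H^1_{\rm loc}$ with values in $\Ks$. Since $g_k$ is bounded, it converges in every $L^q_{\rm loc}$. The discrete Lipschitz bound shows that $\eps_kY_k$, after subtracting constants and passing to a subsequence, converges locally uniformly to some $Y$. The shifts $p_k$ are components of $g_k$ and converge to some $p$. Summation by parts identifies $G=\mL(\nabla Y,p)$. The equations and the stability bound follow by inserting \eqref{eq:test} into \eqref{eq:stab}.

Let $\xi\in\Omega$, let $t$ be small, and put $x_k=\lfloor\xi/\eps_k\rfloor$. By \eqref{eq:local}, the strong convergence, and the Poincar\'e inequality,
\[
\limsup_k\Theta(x_k,t/\eps_k)\le Ct^{2-d}\int_{\xi+(-2t,2t)^d}|\nabla G|^2 .
\]
For any locally integrable $f$, we have $t^{2-d}\int_{B_t(\xi)}|f|\to0$ as $t\to0$, for all $\xi$ outside an $\mathcal H^{d-2}$-null set \cite[\S2.4.3]{EG}. For such $\xi$ and $f=|\nabla G|^2$, Theorem~\ref{th:main}(ii) applies with some $t>0$ and all large $k$. It gives $|\pp^jg_k|\le j!(a_0\eps_k/t)^j$ on a fixed neighbourhood of $\xi$, for each $j$ and all large $k$. On this neighbourhood the convergence is uniform and $G$ is analytic. Let $\Sigma$ be the complement of the union of these neighbourhoods.
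\end{proof}

Thus the wild stable solutions of \cite{KT} are not limits of uniformly stable, defect-free lattice equilibria.

\subsection{The complexity of coarse-graining}
A \emph{dyadic cube} of side $\rho\in\{1,2,4,\dots\}$ is a set $Q=x_Q+\{0,\dots,\rho-1\}^d$ with $x_Q\in\rho\Z^d$. Suppose that $\Lat$ is partitioned into \emph{cells} $Q\cap\Lat$, and extend the partition periodically. Let $\Us_h\subset\Us$ consist of the displacements that are polynomials of degree at most $P$ on each cell. Cells of side $1$ form the atomistic region. Given weights $w_x\ge0$, define the coarse-grained energy
\[
\E_h(y_h):=\sum_{x\in\Lat}w_xV_x\big(Dy_h(x)\big),\qquad y_h\in(\mF x,0)+\Us_h .
\]
This is a quasicontinuum method with a summation rule, as in \cite{KO}. We call it \emph{patch test consistent} if, for the perfect crystal $V_x\equiv V$, the energies $\E_h$ and $\E$ and their first variations on $\Us_h$ agree at all homogeneous deformations. We obtain the weights from the classical argument of Carath\'eodory and Tchakaloff \cite{Tch}. The new point is that a small mesh suffices for every stable equilibrium.

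\begin{theorem}\label{th:cost}
Let $y$ be a stable periodic equilibrium with $n$ defect sites. Suppose that, for some $M\ge1$ and all $x$, the second and third derivatives of $V_x$ are bounded by $M$ within distance $1/M$ of $g(x)$. Then, for each $\tau\in(0,1]$, there are a partition, a degree $P$ and weights such that $\E_h$ is patch test consistent,
\[
\dim\Us_h+\#\{x\in\Lat:w_x\ne0\}\le C(n+1)\log^{2d}(N/\tau),
\]
and $\E_h$ has a local minimiser $y_h$ with $\|Dy_h-Dy\|\le\tau$. The constant $C$ may also depend on $M$.
\end{theorem}
\begin{proof}
Let $L:=16dBa_0/\kappa$ and $P:=\lceil C_1\log(N/\tau)\rceil$, with $C_1$ chosen in Step 4.

\emph{Step 1. The partition.} Call a dyadic cube $Q$ of side $\rho$ with $x_Q\in\Lat$ \emph{good} if
\[
2L\rho+1\le N,\qquad Q_{L\rho}(x_Q)\cap S=\emptyset,\qquad\Theta(x_Q,L\rho)\le\Theta_1,
\]
and \emph{bad} otherwise. There are at most $C(n+1)$ bad cubes of each side. Indeed, if the first condition fails, then there are only $C$ cubes of that side. Otherwise the cubes $Q_{L\rho}(x_Q)$ have bounded overlap modulo $N\Z^d$, so at most $Cn$ of them meet $S$. By \eqref{eq:global}, at most $Cn$ of the others violate the third condition.

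Start from the smallest dyadic cube containing $\Lat$. Repeatedly bisect all bad cubes of side at least $2P^2$, discarding cubes that miss $\Lat$. This leaves at most $C(n+1)\log N$ good cubes of side at least $2P^2$, and at most $C(n+1)$ cubes of smaller side. Split the latter into single sites. Then
\begin{equation}\label{eq:dim}
\dim\Us_h\le C(n+1)\big(P^d\log N+P^{2d}\big)\le C(n+1)\log^{2d}(N/\tau).
\end{equation}

\emph{Step 2. Approximation.} Let $Q$ be one of the good cubes. By Theorem~\ref{th:main}(ii), $|\pp^jg|\le j!(a_0/L\rho)^j$ on $Q_{2\rho}(x_Q)$ for $1\le j\le P+1$. We apply Lemma~\ref{th:chain} with $\Phi=V'$ and $\Phi=V''$, which is permitted because $(P+1)a_0/(L\rho)\le\kappa$. Together with \eqref{eq:V} and \eqref{eq:count}, it gives on $Q$
\[
|\pp^j\sigma|,\ |\pp^j\mA|\le j!\Big(\frac{a_0}{L\rho}\Big)^j\sum_{k=1}^j\binom{j-1}{k-1}B^k\le j!\Big(\frac{2Ba_0}{L\rho}\Big)^j,\qquad1\le j\le P+1 .
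\]

For $x\in Q$, write the translation from $x_Q$ to $x$ as a product of at most $d\rho$ factors $1+\pp_i$, and expand it. Applied to a function $f$, the terms of order at most $P$ form a polynomial in $x$ of degree at most $P$. Group the other terms according to their last $P+1$ difference operators. Each group sums to a difference of order $P+1$ at a site of $Q$. Hence the remainder is at most
\[
\frac{(d\rho)^{P+1}}{(P+1)!}\max_Q|\pp^{P+1}f| .
\]
This is at most $2^{-P}$ for $f=\sigma$ and $f=\mA$. It is at most $d\rho\,2^{-P}$ for $f=y$, since $|\pp^{P+1}y|\le|\pp^Pg|$. On single sites we use the exact values. We obtain $y^0\in(\mF x,0)+\Us_h$ and cellwise polynomials $\sigma^0,\mA^0$ of degree at most $P$ with
\begin{equation}\label{eq:zeta}
|Dy^0-g|,\ |\sigma^0-\sigma|,\ \|\mA^0-\mA\|\le\zeta:=CN2^{-P}\qquad\text{on }\Lat .
\end{equation}

\emph{Step 3. The weights.} Place $x,x'\in\Lat$ in the same \emph{class} if, for each $r\in\Rg\cup\{0\}$, the sites $x+r$ and $x'+r$ lie in the same cell. On each class, $Dv$ for $v\in\Us_h$, $\sigma^0$ and $\mA^0$ are polynomials of degree at most $P$.

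Assign each class to a cell of least side among those that determine it. The others are no smaller and lie within distance $2r_0$ of that cell, so there are only boundedly many possibilities for them. Thus each cell receives at most $C$ classes. A class assigned to a single site has one element.

On each class, Carath\'eodory's theorem for cones provides nonnegative weights, at most $CP^d$ of them nonzero, that sum all polynomials of degree at most $3P$ exactly. The total number of nonzero weights therefore obeys the bound \eqref{eq:dim}. Exactness for constants and for $Dv$, $v\in\Us_h$, gives patch test consistency. It also gives
\begin{equation}\label{eq:w}
\sum w_x=N^d,\qquad\sum w_x|Dv(x)|^2=\|Dv\|^2\quad\text{for }v\in\Us_h .
\end{equation}

\emph{Step 4. Existence and error estimate.} Let $v\in\Us_h$. The functions $\ip{\sigma^0}{Dv}$ and $\ip{\mA^0Dv}{Dv}$ are summed exactly. From \eqref{eq:stab}, \eqref{eq:zeta} and \eqref{eq:w} we get
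\[
\Big|\sum w_x\ip{\sigma}{Dv}\Big|\le2\zeta N^{d/2}\|Dv\|,\qquad\sum w_x\ip{\mA Dv}{Dv}\ge(\gamma-2\zeta)\|Dv\|^2 .
\]
Let $\varrho:=\min\{1,\gamma/4\}/(2M)$, and suppose that $\zeta\le\varrho$. If $\|Dv\|\le\varrho$, then $|D(y^0+v)-g|\le2\varrho$ at every site, so the site Hessians at $y^0+v$ differ from $\mA$ by at most $\gamma/4$. Since $2\zeta\le\gamma/4$ as well, Taylor's theorem gives
\[
\E_h(y^0+v)-\E_h(y^0)\ge\tfrac\gamma4\|Dv\|^2-3M\zeta N^{d/2}\|Dv\| .
\]
The set $\{v\in\Us_h:\|Dv\|\le\varrho\}$ is compact modulo translations. Hence $\E_h(y^0+\cdot)$ has a minimiser $v$ on it, and $\|Dv\|\le12M\zeta N^{d/2}/\gamma$.

We choose $C_1$ so large that $\zeta\le\varrho$, that this bound is less than $\varrho$, and that its sum with $\zeta N^{d/2}$ is at most $\tau$. Then $y_h:=y^0+v$ is a local minimiser with the stated accuracy.
\end{proof}

If $d=2$, Theorem~\ref{th:main}(iii) allows us to drop the condition on $\Theta$ in Step 1. The partition then depends on $y$ only through $S$.

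\section{Conclusion}
We have shown that the regularity required by a/c methods is a consequence of the stability that their analysis already assumes. This holds for arbitrary defects, at large strain, and for multi-lattices. It leads to the Cauchy--Born rule for stable equilibria, and to coarse-grained models whose size is proportional, up to logarithms, to the number of defect sites.

Several questions remain open. In 3D we obtain only partial regularity in general, although this suffices for Theorem~\ref{th:cost}. That theorem bounds the size of the coarse-grained problem, but it does not provide an algorithm that finds the partition without knowledge of the solution. We have not treated body forces or interactions of infinite range. Finally, it would be valuable to have a version of \eqref{eq:global} in which a dislocation is charged only for its core, and not for the surface it has swept.

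\appendix
\section{Proof of Lemma \ref{th:higher}}\label{sec:app}

Let $b_i:=a^{-1}i^{-2}i!\,(a/\rho)^i$. We prove $|\pp^jg(x)|\le b_j$ by induction on $j$, for all $x$ and $\rho$ simultaneously. The case $j=1$ is the hypothesis, so let $j\ge2$.

Let $L$ be a large constant, and put $a:=L^3$ and $\lambda:=\max\{4r_0a,\,2/\delta_*\}$. We require $a\ge\max\{128L,64B\}$. In this proof, $C$ is independent of $j$ and $L$. For $j-1\le l\le j+2$ define
\[
h:=\frac{L\rho}{aj},\qquad t_l:=4^{j+2-l}h,\qquad\nu_l:=\max_{|I|=l}\|\pp_Ig\|_{2,t_l},
\]
where all cubes are centred at $x$. Since $\rho\ge\lambda j^2$, we have
\[
h\ge\max\{j+2,\,2r_0\},\qquad t_{j-1}\le\frac\rho{2j},\qquad\frac{j+2}\rho\le\frac{\delta_*}2 .
\]
Moreover, $hb_l/b_{l-1}=L(l-1)^2/(lj)$, so that
\begin{equation}\label{eq:ratio}
L/4\le hb_l/b_{l-1}\le2L\qquad\text{for }j\le l\le j+2 .
\end{equation}

\emph{Step 1. Lower orders.} Let $\rho':=\rho(1-\frac1{2j})$, so that $\rho'\ge\lambda(j-1)^2$. For $x'\in Q_{t_{j-1}}(x)$, the hypotheses of the lemma hold on $Q_{\rho'}(x')$. Since $(1-\frac1{2j})^{-j}\le2$, the induction hypothesis gives
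\begin{equation}\label{eq:lower}
|\pp^ig|\le2b_i\quad\text{on }Q_{t_{j-1}}(x),\qquad1\le i\le j-1 .
\end{equation}

\emph{Step 2. An energy estimate.} Let $j\le l\le j+2$, $|I|=l$ and $z:=\pp_Iy$. Then $Dz=\pp_Ig$, and $z$ is a component of a difference of $g$ of order $l-1$. On $Q_{3t_l}(x)$ we have $|g_\emptyset-g|\le l/\rho\le\delta_*/2$. Lemma~\ref{th:chain} with $\Phi=V'$ therefore gives
\[
|\pp_I\sigma-\mA Dz|\le\tfrac\gamma2|Dz|+|R_I|,
\]
where $R_I$ is the contribution of the partitions with at least two blocks.

Take $\eta=1$ on $Q_{t_l}(x)$, $\eta=0$ outside $Q_{2t_l}(x)$, and $\eta^\sharp\le C/h$. Summation by parts in the equilibrium equation gives $\sum\ip{\pp_I\sigma}{D(\eta^2z)}=0$. By Lemma~\ref{th:cacc},
\begin{equation}\label{eq:step}
\nu_l\le Ch^{-1}\nu_{l-1}+C\max_{|I|=l}\|R_I\|_{2,3t_l}.
\end{equation}

\emph{Step 3. The remainder.} Suppose that
\begin{equation}\label{eq:proviso}
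\nu_i\le b_i\ \text{ for }j\le i<l,\qquad\text{and}\qquad\max_{|I|=2}\|\pp_Ig\|_{4,4h}\le b_2\ \text{ if }(j,l)=(2,4).
\end{equation}
The translations in $g_J$ stay within $Q_{4t_l}(x)=Q_{t_{l-1}}(x)$. A partition occurring in $R_I$ has at most one block of size at least $j$, except when $(j,l)=(2,4)$ and it consists of two pairs. We estimate a single large block in $L^2$, two large blocks in $L^4$, and all other blocks by \eqref{eq:lower}.

Next, $\sum_{i=1}^{l-1}i^{-2}(l-i)^{-2}\le16\,l^{-2}$ for every $l\ge2$. By induction on $k$, the sum of $(l_1\cdots l_k)^{-2}$ over $l_1+\dots+l_k=l$ is at most $16^{k}l^{-2}$. Hence \eqref{eq:V} and \eqref{eq:count} give
\begin{equation}\label{eq:rem}
\|R_I\|_{2,3t_l}\le C\sum_{k\ge2}\sum_{\#\pi=k}B^kk!\prod_{J\in\pi}2b_{\#J}\le C\,\frac{l!}{l^2}\Big(\frac a\rho\Big)^l\sum_{k\ge2}\Big(\frac{32B}a\Big)^k\le\frac Ca\,b_l .
\end{equation}

\emph{Step 4. Conclusion.} Let $X_l:=h^{l-j}\nu_l/b_j$. By \eqref{eq:ratio} and \eqref{eq:lower}, $X_{j-1}\le8/L$. Whenever \eqref{eq:proviso} holds, \eqref{eq:ratio}, \eqref{eq:step} and \eqref{eq:rem} give
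\[
X_l\le CX_{l-1}+CL^2/a=CX_{l-1}+C/L .
\]
For $l=j$ the condition \eqref{eq:proviso} is empty, so $X_j\le C/L$. For large $L$ this gives $\nu_j\le b_j$, and hence $X_{j+1}\le C/L$.

It follows, again for large $L$, that $\nu_{j+1}\le4X_{j+1}b_{j+1}/L\le b_{j+1}$. By \eqref{eq:sob}, also $\|\pp_Ig\|_{4,4h}\le C(X_j+X_{j+1})b_j\le b_j$ for $|I|=j$. Thus \eqref{eq:proviso} holds for $l=j+2$, and $X_{j+2}\le C/L$. The last inequality in \eqref{eq:sob} now gives
\[
|\pp^jg(x)|\le C(X_j+X_{j+1}+X_{j+2})\,b_j\le(C/L)\,b_j .
\]
We fix $L$, independently of $j$, so large that the above requirements hold and $C/L\le1$. \qed

\section{List of Symbols}
\begin{center}
\begin{tabular}{rl}
$Q_t(x)$, $\pp_I$, $\|\cdot\|_{q,t}$ & cubes, forward differences, averaged norms; \S1.3\\
$g=Dy$, $\mL(\mF,p)$ & strain, homogeneous strain; \S2.1\\
$\sigma$, $\mA$ & first and second derivatives of the site energy; \S2.1\\
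$\Ks$, $\kappa$, $B$ & admissible strains and bounds on $V$; \S2.1\\
$\gamma$, $\delta_*$, $S$, $n$ & stability constant, threshold, defect set and its size; \S2.2\\
$U_\eta$, $\eta^\sharp$, $\bar z$ & notation for cut-offs; \S3.3\\
$\Theta(x,t)$, $\Theta_1$, $a_0$ & scaled variation of the strain, regularity constants; \S4\\
$\Us_h$, $\E_h$, $w_x$ & coarse space, coarse-grained energy, weights; \S5.4
\end{tabular}
\end{center}

\end{document}
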